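# Distillable entanglement and distillable key have no single-shot formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the distillable entanglement and the distillable key of bipartite states, with unlimited two-way classical communication, have no single-shot formula with finite ancillas, even if entropies and nested optimizations are allowed. In a fixed dimension we construct a semialgebraic curve of states of entanglement cost one, on which both rates equal one precisely at the parameters $0,1,\frac12,\frac14,\dots$. Their level sets are therefore not semialgebraic, nor definable in any o-minimal structure. It is also undecidable whether either rate equals one, and whether the entanglement of a state is reversible. Similar results follow for two-way capacities of memoryless channels and for catalytic transformations.

**Contents.** 1. Introduction · 2. Preliminaries · 3. A criterion for lossless distillation · 4. Automata and martingales · 5. Distillation rates are not tame · 6. Capacities and catalysis · Appendix. Technical lemmas

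## 1. Introduction

Polynomial conditions and quantifiers over finite-dimensional ancillas can only describe semialgebraic sets. Blakaj and Wolf [1] turned this into a no-go argument: level sets of the von Neumann entropy are not semialgebraic, so they have no algebraic single-shot characterization. Their obstruction is the logarithm. For the operational rates that remain unknown, however, a formula containing logarithms would be entirely satisfactory.

Here we exclude such formulas for the distillable entanglement $E_D$ and the distillable key $K_D$. Semialgebraic sets are replaced by the larger class of *tame* sets, which accommodates entropies but still cannot contain an infinite discrete subset of the line.

The states we use come from the following situation. Alice and Bob share $L$ pairs of qubits. The $i$-th is a Bell pair and all others are maximally mixed; call this state $\tau_i$. The position $i$ is random, and is recorded in one of $L$ orthonormal product vectors $\phi_i=\alpha_i\otimes\beta_i$:

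$$\rho=\frac1L\sum_{i=1}^L|\phi_i\rangle\langle\phi_i|\otimes\tau_i. \tag{1}$$

One Bell pair suffices to prepare $\rho$. Can it be recovered? This is certainly possible if local operations and classical communication (LOCC) distinguish the $\phi_i$ with arbitrarily small error. We will choose the vectors so that the natural discrimination protocol runs a probabilistic automaton, and succeeds only if that automaton never crosses a threshold.

The difficulty is the converse. A protocol may act on many copies jointly, and may spend some entanglement in order to find the rest. Section 3 shows that any protocol of rate one, even for key, yields a classical protocol for a single copy. As a result, we obtain a continuous semialgebraic curve $\rho_t$, $t\in[0,1]$, with

$$E_D(\rho_t)=1\iff K_D(\rho_t)=1\iff t\in\{0,1,\tfrac12,\tfrac14,\dots\}. \tag{2}$$

The decidability of asymptotic problems in quantum information was raised in [2]. Capacities of channels with memory were shown to be uncomputable in [3], also by means of probabilistic automata. For memoryless channels, no fixed number of uses detects quantum capacity [4], and [5] proves hardness of the quantum capacity and uncomputability of a restricted zero-error capacity. Recently it was shown that squashed entanglement admits no bound on its ancilla [6], and that quantum behaviors are not semialgebraic [7]. None of these results excludes a formula for $E_D$ or $K_D$.

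Several ingredients have a history of their own. States with locally readable labels are the standard examples of reversible entanglement (see [8]). Our labels generalize the domino states of [9], and discrimination in the limit of many rounds was studied in [10]. Section 4 uses bi-martingales [11], a cycle in the spirit of Tartar's four-point configuration, and the local character of rank-one convex hulls (see [12]); for related hulls in secure computation see [13]. The extraction of a protocol from a distribution of small relative entropy follows the method of [14].

## 2. Preliminaries

We write $E_D$, $K_D$ and $E_C$ for the distillable entanglement, distillable key and entanglement cost. All three refer to vanishing error and two-way LOCC. A protocol has finitely many rounds and outcomes, with no bound on either number, and the parties speak alternately. For $K_D$, the eavesdropper holds a purification and the transcript. Logarithms are binary. With $E_R^\infty$ the regularized relative entropy of entanglement, one has [15, 16]

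$$E_D\le K_D\le E_R^\infty\le E_C. \tag{3}$$

For the states in Eq. (1), $E_C\le1$.

A set or function is *tame* if it is definable, with real parameters, in some o-minimal expansion of the real field [17]. Level sets of tame functions are tame, and so are preimages of tame sets under semialgebraic maps. A tame subset of $\mathbb R$ is a finite union of points and intervals.

A *single-shot formula* is a finite expression built from the entries of a state, real constants, arithmetic operations, $\exp$, $\log$, and suprema or infima over finite-dimensional variables. The variables may be constrained by equations and inequalities of the same kind. This covers von Neumann and Rényi entropies, relative entropies, any fixed number of copies, and ancillas whose size is any function of the dimension. By Wilkie's theorem that the real exponential field is o-minimal [18], every single-shot formula is tame.

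A *classical protocol* is a finite two-party protocol with private randomness. We write $\Pi(T|a,b)$ for the probability of transcript $T$ on inputs $a,b$. Inputs that are independent remain so given any initial part of the transcript. We also use that if $X,Y$ are independent given $Z$ under a distribution $Q$, then

$$I_P(X:Y|Z)\le D(P\|Q)\quad\text{for every }P. \tag{4}$$

## 3. A criterion for lossless distillation

A *tile of Alice* consists of

- a unit vector $b$ of Bob, its *guard*;
- an orthonormal family $\mathcal E$ of Alice, its *label basis*;
- finitely many further orthonormal bases of $\operatorname{span}\mathcal E$.

The vectors of all these bases, including $\mathcal E$, are *listed* by the tile. Vectors differing by a phase are identified. A *relation* of the tile is a real function $f$ on its listed vectors with

$$\sum_a f(a)\,|\langle a,e\rangle|^2=0\quad\text{for all }e\in\mathcal E.$$

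The subspace of the tile is $\operatorname{span}\mathcal E\otimes b$. Tiles of Bob are defined symmetrically.

A *tiling* is a finite family of tiles with mutually orthogonal subspaces. The products of label vectors with their guards form an orthonormal family $\phi_1,\dots,\phi_L$, and thus define a state $\rho$ by Eq. (1). Let $\mathcal A,\mathcal B$ be the sets of listed vectors and guards on the two sides. Let $\Omega\subseteq\mathcal A\times\mathcal B$ consist of the pairs formed by the guard and a listed vector of one tile. The tiling is *connected* if the bipartite graph $\Omega$ is.

**Theorem 1.** *Suppose the state of a connected tiling has $K_D(\rho)=1$. Then there is a sequence of classical protocols on $\mathcal A\times\mathcal B$ along which, for every tile of Alice with guard $b$,*

$$\sum_T\Big|\sum_a f(a)\Pi(T|a,b)\Big|\to0\quad\text{for each of its relations }f, \tag{5}$$

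$$\sum_T\min\{\Pi(T|e,b),\Pi(T|e',b)\}\to0\quad\text{for distinct }e,e'\in\mathcal E, \tag{6}$$

*and likewise for every tile of Bob.*

*Remark.* Eq. (6) says that the transcript reveals the label. Eq. (5) says that it reveals nothing complementary to the label.

*Proof.* Fix $\eta\in(0,\frac12)$. In each tile, give the bases positive weights of sum one, with at least $1-\eta$ on the label basis. Identify $\omega=(a,b)\in\Omega$ with $a\otimes b$. It belongs to exactly one tile; let $w(\omega)$ be the total weight of the bases in which it occurs. Then

$$\sum_\omega w(\omega)|\omega\rangle\langle\omega|=\sum_i|\phi_i\rangle\langle\phi_i|. \tag{7}$$

Hence $\mu:=w/L$ is a distribution and $N(\omega|i):=w(\omega)|\langle\omega,\phi_i\rangle|^2$ is a channel. Bold letters denote strings of length $n$, and $\boldsymbol\omega=(\mathbf a,\mathbf b)$.

For arbitrarily large $n$, Lemmas 3 and 4 in the Appendix provide two distributions. The first, $Q(\boldsymbol\omega,T)$, is the law of a classical protocol run on inputs drawn from $\mu^{\otimes n}$. The second, $P(\mathbf i,\boldsymbol\omega,T)$, satisfies

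$$\Delta:=D(P_{\boldsymbol\omega T}\|Q)+D(P\|P_{\mathbf iT}N^{\otimes n})=o(n),$$

$$H(\mathbf i|\alpha_{\mathbf i},T)+H(\mathbf i|\beta_{\mathbf i},T)=o(n).$$

All entropies refer to $P$. By the chain rule and Pinsker's inequality, $\omega_j\ne\phi_{i_j}$ on an expected fraction of at most $\eta+o(1)$ of the positions. Fano's inequality gives

$$H(\mathbf a|\mathbf b,T)\le H(\mathbf a|\mathbf i)+H(\mathbf i|\beta_{\mathbf i},T)+H(\beta_{\mathbf i}|\mathbf b)\le n(\epsilon_\eta+o(1)),$$

where $\epsilon_\eta\to0$ as $\eta\to0$.

We now isolate one position. Put $m=\lfloor n/2\rfloor$. Choose disjoint sets $I,J,\{t\}\subseteq\{1,\dots,n\}$ uniformly at random, with $|I|,|J|$ independent and uniform in $\{0,\dots,m-1\}$. Let $W$ consist of $I,J,t$, the $a_j$ with $j\notin I\cup\{t\}$, and the $b_j$ with $j\notin J\cup\{t\}$. Writing $T_k$ for the $k$-th message, we claim that

$$\begin{aligned}
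&\text{(a)}&&\textstyle\sum_{k:\,\text{Bob speaks}}I(a_t:T_k|b_t,W,T_{<k})\le\Delta/m,\\
&\text{(b)}&&\mathbb E\,D\big(P(a_t|b_t,W)\,\|\,\mu(a_t|b_t)\big)\le\Delta/m,\\
&\text{(c)}&&I(a_t:\mathbf b_J|b_t,W,T)\le\Delta/m,\\
&\text{(d)}&&\mathbb E\,D\big(P(a_t|\mathbf b,W,T,\mathbf i)\,\|\,N(a_t|b_t,i_t)\big)\le\Delta/m,\\
&\text{(e)}&&H(a_t|\mathbf b,W,T)\le H(\mathbf a|\mathbf b,T)/m.
\end{aligned}$$

To see this, fix $J$ and a sequence $S=(t_0,\dots,t_{m-1})$ of distinct positions outside $J$. A random such sequence and a uniform $l$ produce the required distribution via $I=\{t_0,\dots,t_{l-1}\}$ and $t=t_l$. Let $V$ consist of the $a_j$ with $j\notin S$ and the $b_j$ with $j\notin J$. Then $(W,b_t)$ amounts to $(V,a_{t_{l+1}},\dots,a_{t_{m-1}})$. Summing over $l$, the chain rule turns each left-hand side into the same expression with $\mathbf a_S$ in place of $a_t$ and $V$ in place of $(W,b_t)$.

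This gives (e). It also gives (b) and (d), because their reference distributions are products over the positions. For the other two, note that $V$ contains $a_j$ or $b_j$ for every $j$. So $\mathbf a_S$ and $\mathbf b_J$ are independent under $Q$, given $V$ and any initial part of $T$. Eq. (4) yields (c). For the same reason, the $Q$-law of a message of Bob given $(V,\mathbf a_S,T_{<k})$ does not depend on $\mathbf a_S$. Each $I(\mathbf a_S:T_k|V,T_{<k})$ is therefore bounded by the corresponding term in the chain rule for $D(P_{V\mathbf a_ST}\|Q_{V\mathbf a_ST})$. This proves (a). All five bounds also hold with the parties exchanged.

For each value of $W$, define a protocol $\Pi_W$ in which Alice speaks according to $P(T_k|a_t,W,T_{<k})$ and Bob according to $P(T_k|b_t,W,T_{<k})$. Undefined conditionals are chosen arbitrarily. The expected relative entropy of $P(T|\omega_t,W)$ with respect to $\Pi_W(T|\omega_t)$ is the sum in (a) plus its mirror image, and thus $o(1)$.

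Since $\Omega$ is connected, $\mu$ is the only distribution on $\Omega$ whose two conditionals are those of $\mu$. By (b), its mirror image and compactness, $P(\omega_t|W)\to\mu$ in probability. Consequently,

$$\mathbb E_W\sum_{\omega,T}\big|P(\omega_t=\omega,T|W)-\mu(\omega)\Pi_W(T|\omega)\big|=o(1). \tag{8}$$

By (d) and Pinsker's inequality, $P(a_t=a,b_t=b,T|W)$ is $o(1)$-close in this norm to a combination $\sum_i c_{i,b,T,W}N(a,b|i)$. For a relation $f$ of a tile with guard $b$, and every $i$,

$$\sum_a f(a)\frac{N(a,b|i)}{\mu(a,b)}=L\sum_a f(a)|\langle a\otimes b,\phi_i\rangle|^2=0.$$

Hence the sum in Eq. (5), evaluated for $\Pi_W$, has expectation $o(1)$.

By (c) and (e), $H(a_t|b_t,W,T)\le2\epsilon_\eta+o(1)$. This also bounds the error of the best guess of $a_t$. As $\mu(e,b)\ge1/(2L)$ for label vectors, Eq. (8) bounds the expected sum in Eq. (6) by $4L\epsilon_\eta+o(1)$. There are finitely many tiles, and it suffices to treat a basis of their relations. So we can choose $\eta$ small, then $n$ large, and then one value of $W$ for which all the sums are small. ∎

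## 4. Automata and martingales

An *automaton* consists of rational column-stochastic $m\times m$ matrices $M_1,\dots,M_s$ and a rational vector $u\in[-1,1]^m$. Let $K$ be the set of probability vectors $x$ with $\langle u,x\rangle\ge0$. A probability vector $\pi$ is *safe* if $M_{j_k}\cdots M_{j_1}\pi\in K$ for all words $j_1\dots j_k$, including the empty one. We now express safety in terms of product tensors.

Glue $s$ directed cycles of length six at a vertex $p_0$. The resulting graph is bipartite, with classes $\mathsf P\ni p_0$ and $\mathsf Q$, and has no four-cycle. Fix an edge $e_0$ from some $q_0$ to $p_0$. If the edge $e'$ starts where $e$ ends, put

$$A_{e'e}=\begin{cases}\frac1{2s}\mathbb 1&\text{if they meet at }p_0,\\ \frac12M_j&\text{if they meet at the successor of }p_0\text{ on cycle }j,\\ \frac12\mathbb 1&\text{otherwise.}\end{cases}$$

For all other pairs, $A_{e'e}=0$.

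Let $\mathcal V_A=\mathbb R^m\otimes\mathbb R^{\mathsf P}$ and $\mathcal V_B=\mathbb R^{\mathsf Q}$. A vector is *normalized* if its coordinates sum to one, and $\delta_p$ denotes a standard basis vector. For an edge $e$ with ends $p\in\mathsf P$, $q\in\mathsf Q$, write $[x,e]=(x\otimes\delta_p)\otimes\delta_q$. Tensors of the form $\xi=\sum_e[\xi_e,e]$ are *flows*. Define

$$\chi_e(x)=2[x,e]-2\sum_{e'}[A_{e'e}x,e'].$$

For $x\in K$ we call $\chi_e(x)$ an *exit*. If $e$ ends in $\mathsf Q$, all terms share their second factor. If it ends in $\mathsf P$, they share their first factor. Thus $\chi_e(K)=\{v\otimes v':v\in C^A_e,\ v'\in C^B_e\}$, where $C^A_e$ is a polytope of normalized vectors and $C^B_e$ is a single normalized vector. Moreover,

$$[x,e]=\tfrac12\chi_e(x)+\sum_{e'}[A_{e'e}x,e'] \tag{9}$$

is a convex decomposition of one normalized factor, with the other held fixed. If $\pi$ is safe, we can apply it repeatedly, starting from $[\pi,e_0]$, and each step reaches an exit with probability $\frac12$. The converse holds even for approximate exits.

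**Lemma 1.** *Let $\mathcal X$ be a compact set of positive multiples of exits. Consider a uniformly bounded sequence of finite martingales of product tensors, which start at $[\pi,e_0]$ and change the two factors alternately. If their final distance from $\mathcal X$ tends to zero in probability, then $\pi$ is safe.*

*Proof.* Let $\Sigma$ be the set of product tensors in $\operatorname{conv}\mathcal X$. It is compact and does not contain zero, since coordinate sums are positive. Taking expectations shows that $[\pi,e_0]\in\Sigma$.

Every $\xi\in\Sigma$ is a flow whose support is a rectangle in $\mathsf P\times\mathsf Q$. As there is no four-cycle, the support is a star. Let $\mathcal L_e$ be the space of flows supported on $e$ and the edges touching it. If $\xi\in\Sigma$ and $\xi_e\ne0$, then $\xi\in\mathcal L_e$. By compactness, there is an $r>0$ such that each ball of radius $2r$ meets $\Sigma$ inside a single $\mathcal L_e$.

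We construct a locally convex function on $\Sigma$. The edges touching $e$ form a tree, so $\xi\in\mathcal L_e$ lifts to a flow $\tilde\xi$ on one copy of this tree in the universal cover of the graph. The lift $\tilde A$ of $A$ has $\ell^1$ operator norm at most $\frac12$. Set

$$y=(1-\tilde A)^{-1}\tilde\xi,\qquad \varphi_e(\xi)=\sum_{\tilde e}\max\{0,-\langle u,y_{\tilde e}\rangle\},$$

where the sum runs over all edges of the cover. This function is convex and Lipschitz. Extend it to all tensors by first projecting onto $\mathcal L_e$. The lift of a star is unique up to a deck transformation. Hence the restrictions of the $\varphi_e$ to $\Sigma\cap\mathcal L_e$ fit together into one continuous function $\varphi$ on $\Sigma$, which we extend to a bounded continuous function on all tensors.

For $\xi=\chi_e(x)$, the flow $y$ equals $2x$ on one edge and vanishes elsewhere. So $\varphi=0$ on $\mathcal X$. For $\xi=[\pi,e_0]$, different directed paths end on different edges of the cover. So $\varphi([\pi,e_0])$ is a sum, with positive weights, of the numbers $\max\{0,-\langle u,M_{j_k}\cdots M_{j_1}\pi\rangle\}$ over all words. It remains to show that this sum vanishes.

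Interpolate each martingale to a continuous one, $\xi(\tau)$, by sampling every step from a Brownian path and taking conditional expectations. One factor is fixed during a step, so all values remain product tensors. The distance from $\operatorname{conv}\mathcal X$ is a submartingale. Doob's inequality and compactness therefore give $\sup_\tau\operatorname{dist}(\xi(\tau),\Sigma)\to0$ in probability.

Let $\tau_0=0$, and let $\tau_{k+1}$ be the first later time at distance $r$ from $\xi(\tau_k)$, or the final time if there is none. Given $\xi(\tau_k)$, choose $e$ such that $\varphi=\varphi_e$ on the part of $\Sigma$ within distance $2r$. At both $\xi(\tau_k)$ and $\xi(\tau_{k+1})$, the two functions then differ by $o(1)$ in expectation. Jensen's inequality gives

$$\mathbb E\varphi(\xi(\tau_k))\le\mathbb E\varphi(\xi(\tau_{k+1}))+o(1).$$

By orthogonality of increments, $\tau_k$ precedes the final time with probability $O(1/k)$, uniformly along the sequence. For each fixed $k$ we obtain $\varphi([\pi,e_0])\le O(1/k)+o(1)$. Hence $\varphi([\pi,e_0])=0$. ∎

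## 5. Distillation rates are not tame

We can now state the main result.

**Theorem 2.** *For every sufficiently large $d$, the following hold for states on $\mathbb C^d\otimes\mathbb C^d$.*

1. *There is a continuous semialgebraic curve $\rho_t$ with $E_C(\rho_t)=1$ that satisfies Eq. (2). Hence neither $E_D$ nor $K_D$ is tame, and neither has a single-shot formula. The set of reversible states, $\{E_D=E_C\}$, is not tame either.*
2. *Given a state with algebraic entries, each of the statements $E_D(\rho)=1$, $K_D(\rho)=1$ and $E_D(\rho)=E_C(\rho)$ is undecidable.*

*Remarks.* 1. The same holds with "$\ge1$" in place of "$=1$", and for every function between $E_D$ and $K_D$.

2. Part (2) concerns exact values. We do not decide whether the rates can be approximated to any given precision. Part (1) does not cover expressions with an unbounded ancilla. The dimension produced by the proof is very large.

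Both parts follow from one reduction.

**Lemma 2.** *For every automaton there is a continuous semialgebraic map $\pi\mapsto\rho_\pi$ into the states of a fixed bipartite system such that $E_C(\rho_\pi)=1$, $E_D(\rho_\pi)>0$, and*

$$\pi\text{ is safe}\iff E_D(\rho_\pi)=1\iff K_D(\rho_\pi)=1.$$

*For rational $\pi$, the entries of $\rho_\pi$ are algebraic and can be computed from $\pi$.*

*Proof of Theorem 2.* (1) Take a single matrix and a vector,

$$Mx=\big(\tfrac14x_1,\ \tfrac12x_2,\ x_3,\ x_4+\tfrac34x_1+\tfrac12x_2\big),\qquad u=(1,-1,1,0),$$

and let $\pi_t$ be proportional to $(1,3t,2t^2,0)$. Then $\langle u,M^k\pi_t\rangle$ has the sign of $(2^{-k}-t)(2^{-k}-2t)$. So $\pi_t$ is safe precisely when no $2^{-k}$, $k\ge0$, lies strictly between $t$ and $2t$. This gives Eq. (2). The set on its right-hand side is not a finite union of points and intervals.

(2) Rote [19, Theorem 1(d)] constructs two fixed rational stochastic $28\times28$ matrices for which the following is undecidable: given a rational starting distribution, does some word lead to a designated state with probability greater than $1/28$? Write the matrices in column convention and let $u=\frac1{28}\mathbf 1-\delta_1$, where $1$ is the designated state. Such a word exists precisely when the starting distribution is not safe.

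In both parts, larger dimensions are covered by embedding. ∎

*Proof of Lemma 2.* We first delay the automaton by two letters. Replace $M_j$, $u$ and $\pi$ by

$$(x,y,z)\mapsto(0,x,y+M_jz),\qquad(\mathbf 1,\mathbf 1,u),\qquad(\pi,0,0).$$

This preserves safety, and words of length at most one now have $\langle u,\cdot\rangle=1$.

**Coordinates.** Let $B_A$ be a rational polytope of normalized vectors of $\mathcal V_A$ whose relative interior contains all probability vectors and all $C_e^A$. Add a coordinate $s_e$ for each edge and put

$$\Gamma_A=\operatorname{conv}\Big(B_A\times\{0\}\ \cup\ \bigcup_e C^A_e\times\{\pm\delta_e\}\Big).$$

The starting point $v_0=(\pi\otimes\delta_{p_0},0)$ is in its relative interior. Let $(\ell_x)_{x\in\mathsf X}$ be a list of nonnegative affine functions on $\Gamma_A$, consisting of one defining function for each facet, the functions $1\pm s_e$, and two constants indexed by $x_0,x_1$. Scale them so that $\ell_x(v_0)=1$. Define $\Gamma_B$, $v_0'=(\delta_{q_0},0)$ and $(\ell_y)_{y\in\mathsf Y}$ in the same way.

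An *exit pair* is a pair $(x,y)$ for which $\ell_x$ and $\ell_y$ are both of the form $1\pm s_e$, with the same $e$ and any signs. If both vanish at $(v,v')\in\Gamma_A\times\Gamma_B$, then the $\mathcal V_A$- and $\mathcal V_B$-components of $v,v'$ form an exit.

Let $\mathcal S_A\subseteq\mathbb R^{\mathsf X}$ be the span of the vectors $\ell(v)$. Its nonnegative elements are exactly the multiples $t\ell(v)$ with $t\ge0$, $v\in\Gamma_A$. It is cut out by finitely many equations $\sum_xc_xX(x)=0$. As it contains $\ell(v_0)=\mathbf 1$, each equation has $\sum_xc_x=0$. Normalizing $\sum_x|c_x|=2$, we obtain orthonormal pairs

$$c^\pm=\sum_x\sqrt{\max\{\pm c_x,0\}}\;|x\rangle.$$

We choose rational equations once, for the unscaled functions, and then rescale them. The $c^\pm$ then depend continuously and semialgebraically on $\pi$. We do the same for Bob.

**The tiling.** Consider any set $R$ of members of exit pairs that meets every exit pair. For each such $R$ we build a *ring*. This is a cyclic sequence $r_1,r_2,\dots$ of length at least four, with $r_j\in\mathsf X$ for odd $j$ and $r_j\in\mathsf Y$ for even $j$. It consists of the elements of $R$, padded with constants.

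Position $j$ of a ring carries a set $G_j$ of new basis vectors, on the same side as $r_j$. These serve as guards. Each of the following tiles gets a guard of its own, and the $G_j$ contain nothing else. Every ring has:

- **(T1)** For each $j$, a tile listing the basis $\{|r_j\rangle\}\cup G_j$. Its label basis is the Fourier transform of this basis, and its guard is in $G_{j-1}$.
- **(T2)** A tile with label basis $\{|x\rangle\}_{x\in\mathsf X}$ whose further bases contain all $c^\pm$. Its guard is in $G_2$.
- **(T3)** For each equation, a tile listing $c^+,c^-$, with label basis $(c^+\pm c^-)/\sqrt2$. Its guard is in $G_2$.
- The counterparts of (T2) and (T3) for Bob, with guards in $G_1$.

For a function $X$ on $\mathcal A$, the relations of these tiles include

$$X(g)=X(r_j)\ \ (g\in G_j),\qquad X(c^\pm)=\sum_x\max\{\pm c_x,0\}X(x),\qquad X(c^+)=X(c^-). \tag{10}$$

The last two imply $X|_{\mathsf X}\in\mathcal S_A$.

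Tiles of the same party are orthogonal because their guards are. Tiles of different parties are orthogonal unless each contains the guard of the other in its span. That would require two (T1) tiles each preceding the other, which is impossible in a ring of length at least four. The tiling is also connected. Every listed vector is adjacent to a guard, (T1) connects the guards around each ring and attaches them to the $r_j$, and (T2) connects all of $\mathsf X$ and all of $\mathsf Y$.

Let $\rho_\pi$ be the state of this tiling. Only the label bases in (T3) depend on $\pi$, so $\pi\mapsto\rho_\pi$ has the stated regularity and computability.

**Safety implies $E_D=1$.** For $v\in\Gamma_A$, let $O_A(v)$ be the diagonal operator with entry $\ell_x(v)$ at $|x\rangle$ and entry $\ell_{r_j}(v)$ on $G_j$. It is positive semidefinite and affine in $v$, and $O_A(v_0)=\mathbb 1$. Define $O_B$ likewise. A convex decomposition $v=\sum_kp_kv_k$ gives a local measurement that changes the accumulated Kraus operator from $O_A(v)^{1/2}$ to $\sqrt{p_k}\,O_A(v_k)^{1/2}$.

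These operators keep every label basis orthogonal. They are scalar on the span in (T1) and diagonal in (T2). In (T3), $\langle c^++c^-|O_A(v)|c^+-c^-\rangle=\sum_xc_x\ell_x(v)=0$.

If $\pi$ is safe, the parties follow Eq. (9), with all $s_e=0$. On reaching an exit of edge $e$, each splits $s_e=0$ into $s_e=\pm1$. Both members of some exit pair now vanish. So in every ring some $G_j$ has been annihilated, and the tiles with guards in $G_j$ are ruled out.

One of these is the (T1) tile at position $j+1$, the only tile that involves $G_{j+1}$ in superposition. The owner of $G_{j+1}$ can therefore measure the projections onto its elements and their joint complement, without disturbing any remaining candidate. If a guard is found, the tile is known and the other party reads the label. Otherwise the tiles with guards in $G_{j+1}$ are ruled out, and the parties proceed to $G_{j+2}$. After going around all rings they know $i$, and hold a Bell pair.

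Since $O_A,O_B$ are bounded, the probability of not having reached an exit after $k$ steps is $O(2^{-k})$. Hence $E_D=K_D=1$. The first step is available for every $\pi$, because of the delay, and the operators at its exit are invertible. So $E_D>0$ in all cases.

**The cost is always one.** Let $y=(1-A)^{-1}[\pi,e_0]$, now on the finite graph. Then $y_e\ge0$ and $[\pi,e_0]=\frac12\sum_e\chi_e(y_e)$. The first visit to an edge involves at most one letter, and the later visits have less total weight than the first. Hence $\langle u,y_e\rangle\ge0$, and $[\pi,e_0]$ is a convex combination of exits.

Applying $O_A\otimes O_B$ turns this combination into a measurement with product Kraus operators, each outcome of which is an exit. Followed by the procedure above, it is a separable operation that converts $\rho_\pi$ into a Bell pair. The relative entropy of entanglement cannot increase under separable operations. So $E_R^\infty(\rho_\pi)\ge1$, and $E_C=1$ by Eq. (3).

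**$K_D=1$ implies safety.** Take the protocols of Theorem 1. Let $\epsilon\to0$ be a positive upper bound on the sums in Eq. (6), and on those in Eq. (5) for the relations (10) of both parties. Put $\delta=\epsilon^{1/4}$.

Run each protocol on independent uniform inputs from $\mathsf X$ and $\mathsf Y$. After $k$ messages, let $X_k(a)$ be the product of the probabilities of Alice's messages on input $a\in\mathcal A$, rescaled to have average one on $\mathsf X$. Define $Y_k$ likewise. Then $X_k(a)Y_k(b)$ is the likelihood ratio of the partial transcript on inputs $(a,b)$ against the uniform inputs. On $\mathsf X\times\mathsf Y$ it is a bounded martingale, and each step changes only one of $X_k,Y_k$.

For a relation $f$ with guard $b$, the triangle inequality bounds the expectation of $|\sum_af(a)X_k(a)|\,Y_k(b)$ at any stopping time by the sum in Eq. (5). Outside an event of probability $o(1)$, we thus have the following, together with their mirror images:

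1. $|\sum_af(a)X_k(a)|\,Y_k(b)\le\delta^2$ for all $k$ and all relations (10).
2. At the end, $\min\{X(x_0),X(x_1)\}\,Y(b)\le\delta^2$ for the guard $b$ of each (T2) tile.
3. A coordinate in $\mathsf X$ that has fallen below $2\delta$ never again exceeds $\sqrt\delta$.

The second statement comes from Eq. (6), and the third from the maximal inequality for nonnegative martingales.

Say that a ring *breaks* when one of its guards first has a value below $\delta$. Before this, all its relations hold to within $\delta$. They still do at the moment of breaking. Indeed, if Alice has just spoken, the guards of her tiles are unchanged, and so is the function entering Bob's relations.

Whenever the relations hold to within $\delta$, compactness shows that $X_k|_{\mathsf X}$ is $o(1)$-close to some $t\ell(v)$, with $v\in\Gamma_A$ and $t$ in a fixed compact subset of $(0,\infty)$. The same is true for Bob. In particular, the constant coordinates are bounded away from zero. By statement 2, every ring must therefore break. When it does, the (T1) relations show that some $r_j$ has a value below $2\delta$. This $r_j$ is not a constant, so it lies in $R$.

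Stop when the last ring breaks, or at the end if that never happens. On the event considered, every $R$ then contains a coordinate of value at most $\sqrt\delta$. So both members of some exit pair have value at most $\sqrt\delta$; otherwise the members with larger values would form an admissible $R$.

The $\ell_x$ span the affine functions on $\Gamma_A$. Hence there is a linear map $\Lambda_A$ sending $\ell(v)$ to the $\mathcal V_A$-component of $v$, and likewise a map $\Lambda_B$. The stopped martingales $\Lambda_A(X_k|_{\mathsf X})\otimes\Lambda_B(Y_k|_{\mathsf Y})$ start at $[\pi,e_0]$. With probability $1-o(1)$ they end $o(1)$-close to a fixed compact set of positive multiples of exits. By Lemma 1, $\pi$ is safe. ∎

## 6. Capacities and catalysis

Let $Q_2$ and $P_2$ be the quantum and secret-key capacities of a memoryless channel assisted by two-way classical communication.

**Corollary 1.** *For suitable fixed input and output dimensions, neither $Q_2$ nor $P_2$ is tame. For a fixed rational $c$, it is undecidable whether either capacity of a channel with algebraic entries is at least $c$.*

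*Proof.* Given $\rho$ on $\mathbb C^d\otimes\mathbb C^d$, add a vector $|\bot\rangle$ to Bob's space and put

$$\rho'=\tfrac1d\rho+\tfrac1d(\mathbb 1-\rho_A)\otimes|\bot\rangle\langle\bot|.$$

Bob can tell the two terms apart, and the second is a product. So both distillation rates of $\rho'$ are those of $\rho$ divided by $d$.

Let $\mathcal N_\rho$ teleport its input through $\rho'$ and give Bob his system together with the outcome of the Bell measurement. By the usual simulation argument [20, 21], a protocol with $n$ uses of $\mathcal N_\rho$ is an LOCC protocol on $n$ copies of $\rho'$. Conversely, if Alice sends half of a maximally entangled state and Bob announces the outcome, they obtain $\rho'$ up to a known local unitary. Thus $Q_2(\mathcal N_\rho)=E_D(\rho)/d$ and $P_2(\mathcal N_\rho)=K_D(\rho)/d$. Since $\rho\mapsto\mathcal N_\rho$ is affine, Theorem 2 applies with $c=1/d$. ∎

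The motivating example of [1] was a set of states reachable with a catalyst of unbounded dimension. That set is described by an entropy inequality and is therefore tame. Its counterpart for entanglement is not. Say that $\rho$ *yields a Bell pair catalytically* if, for every $\epsilon>0$, some LOCC protocol maps $\rho\otimes\sigma$, for some catalyst $\sigma$, to a state whose first marginal is $\epsilon$-close to a Bell pair and whose second marginal is $\sigma$.

**Corollary 2.** *In every sufficiently large dimension, the set of states that yield a Bell pair catalytically is not tame, and membership in it is undecidable.*

*Proof.* By [22, Theorems 1 and 2], a state with $E_D>0$ yields a Bell pair catalytically if and only if $E_D\ge1$. All states in Lemma 2 have $E_D>0$. ∎

## Appendix. Technical lemmas

We use the notation of Section 3. The first lemma replaces a key distillation protocol by a measurement on the labels alone, at the price of a small relative entropy.

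**Lemma 3.** *Let $\rho$ be as in Eq. (1), with $K_D(\rho)=1$. For arbitrarily large $n$, there are an LOCC measurement $\{E_T\}$ on $n$ label systems, indexed by its transcript, and a distribution $P(\mathbf i,T)$ such that*

$$D(P\|Q_0),\qquad H_P(\mathbf i|\alpha_{\mathbf i},T),\qquad H_P(\mathbf i|\beta_{\mathbf i},T)$$

*are all $o(n)$. Here $Q_0(\mathbf i,T)=L^{-n}\langle\phi_{\mathbf i}|E_T|\phi_{\mathbf i}\rangle$.*

*Proof.* Fix a small $\delta>0$. Take protocols on $\rho^{\otimes n}$ with error $o(1)$ and a key of $M\ge2^{(1-\delta)n}$ values. Let $P_0(\mathbf i,T)$ be the law of labels and transcript. Define $\{E_T\}$ by running the same protocol with all $nL$ qubit pairs maximally mixed.

Keep all discarded local systems, including copies of the keys, in registers $S_A,S_B$. Each transcript then corresponds to one product operator. After inserting $\alpha_{\mathbf i}$, Alice's factor maps $nL$ qubits to $\mathbb C^M\otimes S_A$. Regard it as a vector in $\mathbb C^M\otimes S_A\otimes(\mathbb C^2)^{\otimes nL}$ and normalize it to a unit vector $\kappa$. Bob's unit vector $\lambda$ is defined likewise, and depends only on $(\beta_{\mathbf i},T)$.

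Let $G$ be the $n$ positions of the Bell pairs. The other qubits of $\kappa$ and $\lambda$, denoted $R_A$ and $R_B$, serve as purifications of the noise. The output is proportional to

$$\psi=\sum_{z\in\{0,1\}^G}\langle z|_G\,\kappa\otimes\langle z|_G\,\lambda,\qquad\text{and}\qquad P_0(\mathbf i,T)=2^n\|\psi\|^2\,Q_0(\mathbf i,T). \tag{11}$$

The eavesdropper can obtain $\mathbf i,R_A,R_B$ from her purification. By security and Uhlmann's theorem, with probability $1-o(1)$ there is a purified private state [15]

$$\gamma=M^{-1/2}\sum_k|k,k\rangle\otimes\zeta_k\qquad\text{with}\qquad|\langle\gamma,\psi\rangle|\ge\tfrac12\|\psi\|.$$

Here $S_A,S_B$ are enlarged if necessary, and the $\zeta_k$ are unit vectors on $S_AS_BR_AR_B$ with a common marginal $\sigma$ on $R_B$. Call $(\mathbf i,T)$ *good* if such a $\gamma$ exists and $P_0(\mathbf i,T)\ge Q_0(\mathbf i,T)/4>0$. For large $n$, good pairs have probability at least $\frac12$. Let $P$ be $P_0$ conditioned on them.

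For a good pair, consider the Schmidt decomposition of $\kappa$ between $G$ and the rest. Delete the terms of squared coefficient greater than $16/M$, and write the remainder as $\sum_{k,z}|k\rangle|\kappa_{k,z}\rangle|z\rangle_G$. This replaces $\psi$ by $(1-E)\psi$, where $E$ is a projection of rank at most $M/16$ on $\mathbb C^M\otimes S_AR_A$. The marginal of $\gamma$ on that space is at most $\mathbb 1/M$, so $\|E\gamma\|\le\frac14$. Hence $|\langle\gamma,(1-E)\psi\rangle|\ge\frac14\|\psi\|$.

Define operators $J_k=\sum_z|z\rangle\langle\kappa_{k,z}|$ from $S_AR_A$ to $G$, and put

$$F=\sum_kJ_kJ_k^*,\qquad\theta=\sum_k|k\rangle\otimes J_k\zeta_k.$$

The vector $\theta$ lies in the same space as $\lambda$. We have $\operatorname{tr}F\le1$, $F\le(16/M)\mathbb 1$, $\|\theta\|\le1$ and

$$|\langle\theta,\lambda\rangle|=\sqrt M\,|\langle\gamma,(1-E)\psi\rangle|\ge\tfrac14\sqrt M\,\|\psi\|.$$

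This has two consequences. First, $\|\psi\|^2\le16/M$, so Eq. (11) gives $P\le32\cdot2^{\delta n}Q_0$. Second, goodness gives $\|\psi\|^2\ge2^{-n}/4$, so

$$|\langle\theta,\lambda\rangle|\ge c:=\tfrac18\,2^{-\delta n/2}. \tag{12}$$

Now take good pairs $(\mathbf i,T)$ and $(\mathbf i',T)$ with $\beta_{\mathbf i}=\beta_{\mathbf i'}$, at Hamming distance $h$. Put $C=G\cap G'$, $U=G\setminus G'$ and $U'=G'\setminus G$, so that $|C|=n-h$. Use indices $g,y,y'$ for these three registers, $x,x'$ for the domains of $J_k,J_k'$, and $r$ for $S_B$ and the remaining qubits. Then

$$\langle\theta,\theta'\rangle=\sum_{k,g,x,x',r}\Big(\sum_y\overline{(J_k)_{gy,x}}\,(\zeta'_k)_{x'yr}\Big)\Big(\sum_{y'}(J'_k)_{gy',x'}\,\overline{(\zeta_k)_{xy'r}}\Big).$$

The marginals $\sigma,\sigma'$ do not depend on $k$. The Cauchy–Schwarz inequality therefore yields

$$|\langle\theta,\theta'\rangle|^2\le\operatorname{tr}[F(\mathbb 1_C\otimes\sigma'_U)]\ \operatorname{tr}[F'(\mathbb 1_C\otimes\sigma_{U'})]\le\big(16\cdot2^{\delta n-h}\big)^2.$$

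For $h\ge3\delta n$ and large $n$, the overlap is at most $c^2/2$.

Suppose $q$ good strings share $(\beta_{\mathbf i},T)$ and have mutual distances at least $3\delta n$. Sum their vectors $\theta$, with phases aligned to $\lambda$. Eq. (12) gives $q^2c^2\le q+q^2c^2/2$, so $q\le2/c^2$. The good strings with given $(\beta_{\mathbf i},T)$ are thus covered by $128\cdot2^{\delta n}$ Hamming balls of radius $3\delta n$. This bounds $H_P(\mathbf i|\beta_{\mathbf i},T)/n$, for large $n$, by a quantity that vanishes with $\delta$. The same argument applies to Alice. Finally, let $\delta\to0$ sufficiently slowly. ∎

The second lemma is an uncertainty relation. A transcript that determines the labels cannot carry information about the other listed bases beyond what the labels imply.

**Lemma 4.** *Suppose the $\phi_i$ come from a tiling, and put $Q(\boldsymbol\omega,T)=\mu^{\otimes n}(\boldsymbol\omega)\langle\boldsymbol\omega|E_T|\boldsymbol\omega\rangle$. Then $Q$ is the law of a classical protocol with inputs drawn from $\mu^{\otimes n}$. The distribution $P$ of Lemma 3 has an extension to $(\mathbf i,\boldsymbol\omega,T)$ with*

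$$D(P_{\boldsymbol\omega T}\|Q)+D(P\|P_{\mathbf iT}N^{\otimes n})=o(n).$$

*Proof.* On product inputs, the law of each message depends only on the speaker's input and the earlier messages. This proves the first assertion.

Let $\mathbf z$ be the string of tiles containing $\phi_{i_1},\dots,\phi_{i_n}$. Within each tile, one of the two factors is fixed. So $\alpha_{\mathbf i}$ and $\beta_{\mathbf i}$ are independent under $Q_0$ given $\mathbf z$, and hence given $(\mathbf z,T)$. By Eq. (4) and Lemma 3,

$$H_P(\mathbf i|\mathbf z,T)\le H_P(\mathbf i|\alpha_{\mathbf i},T)+H_P(\mathbf i|\beta_{\mathbf i},T)+I_P(\alpha_{\mathbf i}:\beta_{\mathbf i}|\mathbf z,T)=o(n).$$

Write $w$ and $N$ also for their $n$-fold products. By Eq. (7) and the triangle inequality,

$$\begin{aligned}
Z:=\sum_{\boldsymbol\omega}\sqrt{N(\boldsymbol\omega|\mathbf i)Q(\boldsymbol\omega,T)}
&=L^{-n/2}\sum_{\boldsymbol\omega}w(\boldsymbol\omega)\,|\langle\boldsymbol\omega,\phi_{\mathbf i}\rangle|\,\|E_T^{1/2}\boldsymbol\omega\|\\
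&\ge L^{-n/2}\|E_T^{1/2}\phi_{\mathbf i}\|=\sqrt{Q_0(\mathbf i,T)}.
\end{aligned}$$

Define $P(\boldsymbol\omega|\mathbf i,T)=\sqrt{N(\boldsymbol\omega|\mathbf i)Q(\boldsymbol\omega,T)}/Z$. On the support of $P$,

$$\frac{P(\boldsymbol\omega|\mathbf i,T)}{N(\boldsymbol\omega|\mathbf i)}\cdot\frac{P(\mathbf i,\boldsymbol\omega,T)}{Q(\boldsymbol\omega,T)}=\frac{P(\mathbf i,T)}{Z^2}\le\frac{P(\mathbf i,T)}{Q_0(\mathbf i,T)}.$$

Taking logarithms and expectations bounds the sum in the lemma by $D(P_{\mathbf iT}\|Q_0)+H_P(\mathbf i|\boldsymbol\omega,T)$. Since $\boldsymbol\omega$ determines $\mathbf z$, both terms are $o(n)$. ∎
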